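\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\oF}{\overline{F}}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
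\DeclareMathOperator{\dlog}{dlog}

\title{Compact moduli of hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every moduli space of polarized hyperk\"ahler manifolds, in any
dimension and of any deformation type, has a compactification by stable pairs
$(X,\epsilon R)$ whose normalization is toroidal. Its fan can be chosen to
refine any given fan. We also extend the notion of a {\it recognizable divisor}
from K3 surfaces to all dimensions, and show that such divisors always give
semitoroidal compactifications.
\end{abstract}
\maketitle

\section{Introduction}

Let $(X,L)$ be a polarized hyperk\"ahler manifold of dimension $d=2n$. By the
Torelli theorem \cite{Ver13,Mar11}, its component of the moduli space is Zariski
open in a Type IV arithmetic quotient $F_0=\bD/\Gamma_0$. There are two ways to
compactify $F_0$. Periods give the toroidal compactifications \cite{AMRT} and,
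more generally, the semitoroidal ones \cite{Loo03}. Geometry gives one
compactification for each {\it canonical choice of polarizing divisor}, that is,
for each divisor $R\in|mL|$ varying algebraically over the moduli stack. It is the
closure of the pairs $(X,\epsilon R)$ in the KSBA moduli space of stable pairs,
and we write $\oF_0^R$ for its normalization. The basic question is whether the
two constructions ever agree.

For K3 surfaces, Alexeev and Engel \cite{AE23} proved that $\oF_0^R$ is
semitoroidal when $R$ is {\it recognizable}, and that the sum of the rational
curves in $|L|$ is recognizable. In \cite{AE21} they studied the flex divisor as a
second candidate, as part of the search for modular compactifications which are
toroidal. Such compactifications are known for principally polarized abelian
varieties \cite{Ale02} and for some spaces of lattice-polarized K3 surfaces, such
as the elliptic ones \cite{ABE22}.

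Much less is known in higher dimension. Odaka \cite{Oda22} proves semitoroidality
for a modular compactification which is assumed to exist, to be log canonical,
and to satisfy a Hodge-theoretic condition. Birkar \cite{Bir26} constructs
polarizing divisors from jets, for instance on the variety of lines of a cubic
fourfold, and asks how the resulting spaces compare with toroidal ones.
Kennedy-Hunt \cite{KH26} studies the generalized Kummer locus and describes the
general problem as largely open.

Our main result answers the question for all deformation types, known or not:

\begin{theorem}\label{main}
Let $F_0$ be the period space of a connected component of the moduli space of
polarized hyperk\"ahler manifolds, and let $\Sigma$ be an admissible fan for
$F_0$. There is a canonical choice of polarizing divisor $R\in|mL|$, defined over
all of $F_0$, for which $\oF_0^R$ is the toroidal compactification of a fan
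refining $\Sigma$.
\end{theorem}

So every toroidal compactification is dominated by a modular one. Already for
polarized K3 surfaces, this strengthens the existence statement of \cite{AE23}
from semitoroidal to toroidal. Here ``canonical'' has the technical meaning
above: our $R$ depends on choices, and we give no bound for $m$.

A general ample divisor on the universal family does not work. The limit of $R$
must avoid the zero-dimensional strata of every maximal degeneration. These
strata move in complete families, which an ample divisor has to meet. For K3
surfaces the problem is solved by Kulikov models and the rigidity of rational
curves. We use neither. In Definition \ref{def:rec} we define recognizability by
valuations, and our second result is:

\begin{theorem}\label{second}
If $R$ is recognizable, then $\oF_0^R$ is semitoroidal. A sum of recognizable
divisors is recognizable.
\end{theorem}

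We then build recognizable divisors by gluing local sections near the cusps. The
local sections are chosen so that their leading terms can never cancel.

Several ideas are borrowed. Working with one boundary divisor at a time, and the
characterization of semitoroidal compactifications that we use, come from
\cite{AE23}; see also the account in \cite{Oda22}. The minimal model program over
a smooth base is used in the same spirit by Koll\'ar and Xu \cite{KX20}.
Lemma~\ref{orth} is a version, over a base of any dimension, of the simultaneous
diagonalization of valuations by higher rank degenerations due to Blum and Liu
\cite{BL26}. The functional in Lemma \ref{trace} imitates the constant term of a
theta function expansion, and the gluing imitates Richberg's patching of
plurisubharmonic functions.

In Section \ref{sec:models} we construct $K$-trivial models over the boundary.
Section \ref{sec:rec} defines recognizability and proves Theorem \ref{second}.
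The local sections are constructed in Section \ref{sec:local}, and
Section \ref{sec:glue} glues them and proves Theorem \ref{main}.

\section{Models}\label{sec:models}

We work over $\C$. Let $S$ be a smooth variety of dimension $r$ and $U\subset S$ a
dense open set. Let $f\colon X_U\to U$ be projective with connected fibers, with
$X_U$ normal, and let $\Omega$ be a generator of $\omega_{X_U/U}$. Put
$\vol(b)=\int_{X_b}|\Omega|^2$.

\begin{definition}
We call $\Omega$ {\it tame} if $\vol\in L^p_{\rm loc}(S)$ for all $p<\infty$.
\end{definition}

Suppose $\Omega$ is tame, and let $y_1,\dots,y_r$ be local coordinates on $S$. By
the theorems of Fubini and H\"older, $|\Omega\wedge dy|^2/|y_1\cdots
y_r|^{2-2\epsilon}$ is integrable, locally over $S$, for all $\epsilon>0$. So on
any resolution of any extension of $X_U$ over $S$, the form $\Omega\wedge dy$ is
regular, and
\begin{equation}\label{logpoles}
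\Omega\wedge\dlog y_1\wedge\dots\wedge\dlog y_r\ \text{ has at most simple poles.}
\end{equation}
Let $P=\{t=0\}\subset S\setminus U$ be a prime divisor. An {\it lc place over $P$}
is a divisorial valuation $v$ of $\C(X_U)$, dominating $P$, along which
$t^{-1}\Omega\wedge dy$ has a pole. Its {\it multiplicity} is $v(t)$.

\begin{theorem}\label{extend}
Let $\Omega$ be tame and let $L$ be a relatively ample Cartier divisor on $X_U$.
Over each prime divisor in $S\setminus U$, choose a non-empty finite set of lc
places $v$ of multiplicity one, and choose integers $a_v$. Let $\cR_m$ be the
sheaf on $S$ of sections $s$ of $mL$ with $v(s)\geq ma_v$ for all chosen $v$. Then:
\begin{enumerate}
\item $\bigoplus\cR_m$ is finitely generated, and $Y={\rm Proj}\bigoplus\cR_m$ is a
flat extension of $X_U$ over $S$ with slc fibers.
\item $\Omega$ generates $\omega_{Y/S}$, and every prime divisor of $Y$ outside
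$X_U$ is a chosen place.
\item For $m\geq1$ we have $\cR_m=f_*\cO_Y(m\cL)$, where $\cL$ is an ample
$\Q$-Cartier Weil divisor and $\cO_Y(m\cL)$ is Cohen-Macaulay. The sheaf $\cR_m$ is
locally free and commutes with base change.
\end{enumerate}
\end{theorem}

\begin{proof}
We work locally on $S$. Take a normal projective extension $\overline X\to S$ on
which the chosen places are divisors, and a log resolution $Y_1$. Let $N$ be the
reduced sum of the divisors of $Y_1$ over $S\setminus U$ which were not chosen.
By \cite{BCHM}, we may replace $(Y_1,\frac12N)$ by a minimal model over
$\overline X$. Since $\Omega\wedge dy$ is regular on resolutions, $X_U$ has
canonical singularities, so $Y_1$ is now crepant over $X_U$.

The form $\Omega\wedge dy$ has order zero along an lc place of multiplicity one.
Hence $K_{Y_1}+\frac12N$ is $\Q$-linearly equivalent to an effective divisor with
support $N$. This divisor is {\it very exceptional}: it is vertical, and each
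prime divisor of $S$ is dominated by a divisor not contained in it. In this
situation the minimal model program with scaling terminates and contracts the
divisor \cite[Thm.~1.8]{Bir12}. It changes nothing over $U$. We obtain a
$\Q$-factorial $Y_2$ with canonical singularities and $K_{Y_2}=0$, whose divisors
over $S\setminus U$ are exactly the chosen places. So $\cR_m=f_*\cO(mL_2)$ for a
relatively big Weil divisor $L_2$. By \cite{BCHM} it has an ample model $(Y,\cL)$,
and (2) follows.

By \eqref{logpoles}, the pair $(Y,f^*H)$ is lc for every snc divisor $H\subset S$.
Over a smooth base this is equivalent to local stability
\cite[4.54--4.55]{Kol23}, so $f$ is flat with slc fibers. Finally $\cO_Y(m\cL)$ is
Cohen-Macaulay \cite[Cor.~5.25]{KM98}, hence flat over $S$, and it has no higher
direct images by Kawamata-Viehweg vanishing. This gives (3).
\end{proof}

We recall the asymptotics of $\vol$ over a curve with coordinate $t$. Let
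$(W,\Delta)$ be a dlt pair, projective over the curve with connected fibers,
where $\Delta=(W_0)_{\rm red}$ and $\Omega\wedge\dlog t$ has divisor $-\Delta$. All
minimal strata $Z$ lie on the same number $k+1$ of components of $\Delta$
\cite[Thm.~4.40]{Kol13}, and by \cite[Thm.~A and Sec.~8]{BJ17},
\begin{equation}\label{mass}
\vol(t)=(-\log|t|)^k\Big(\sum_Z \mu_Z\int_Z|\Res_Z\Omega|^2+o(1)\Big).
\end{equation}
Here $\mu_Z>0$ depends only on the multiplicities of the components through $Z$.
If $k=0$, then $\Delta$ is irreducible.

Now we turn to hyperk\"ahler manifolds. The orthogonal complement of the
polarization has signature $(2,r)$, where $r=b_2-3$. If $r\leq1$ then $F_0$ is a
point or a curve and there is nothing to prove, so we assume $r\geq2$. Fix a neat
normal subgroup $\Gamma\subset\Gamma_0$ of finite index, and put
$G=\Gamma_0/\Gamma$ and $F=\bD/\Gamma$. Let $F^*$ be the Baily-Borel
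compactification and $\cH$ its ample Hodge bundle.

The moduli stack with level $\Gamma$ structure is a gerbe over an open set
$U\subset F$. Its stabilizer is the finite group $\Aut_0$ of automorphisms acting
trivially on $H^2$, which is a deformation invariant \cite[Thm.~2.1]{HT13}. The
coarse space of the universal family is a family $X_U\to U$ whose fibers are the
quotients of our manifolds by $\Aut_0$. They have canonical singularities and
trivial canonical bundle. We have $f_*\omega_{X_U/U}=\cH^n$, and by the Fujiki
relation $\vol$ is a constant multiple of the squared Petersson norm. From now on
$\Omega$ is a local generator of $\cH^n$ on $F^*$, and $X$ denotes the following
family.

\begin{proposition}\label{family}
$X_U$ extends to a flat projective $G$-equivariant family $f\colon X\to F$ whose
fibers have canonical singularities, with $\omega_{X/F}=f^*\cH^n$. Its pullback to
any smooth variety dominating $F$ is $\Q$-factorial of relative Picard number one.
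\end{proposition}

\begin{proof}
Let $P\subset F\setminus U$ be a prime divisor. A general point of $P$ is the
period of a manifold in the given marked component on which the polarizing class
is nef and big \cite{Huy99}, \cite[Sec.~5]{Mar11}. Its deformations preserving this
class are parameterized by a neighborhood of the point. Take the relative ample
model and divide by $\Aut_0$. The result is a projective analytic family with
canonical fibers, which agrees with $X_U$ over a dense open set. The
identification is bimeromorphic, because polarized isomorphisms form a generically
finite constructible set in a relative Hilbert scheme. So the part of this family
over $P$ is an lc place of multiplicity one. Since $\vol$ is locally bounded on
$F$, we have $k=0$ in \eqref{mass}, and there is no other lc place over $P$.

Theorem \ref{extend} now gives $X$, and the uniqueness of the places gives the
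action of $G$. Applying \eqref{mass} along a general curve through any point of
$F$ shows that the fiber is klt. It is Gorenstein, hence canonical. The last
statement holds because all fibers are integral and the geometric generic fiber
is a finite quotient of a manifold of Picard number one.
\end{proof}

Let $L$ be a relatively ample line bundle on $X$. We will replace it by powers
freely.

At a $0$-cusp, $\bD$ is a tube domain over a hyperbolic cone $\cC$, with
coordinate $z$ and monomials $q^g=\exp(2\pi i\,g\cdot z)$. Let $\cC^+$ be the
union of $\cC$ and its rational isotropic rays. A rational ray
$\lambda\subset\cC^+$ gives an open boundary divisor $D_\lambda$ and a smooth
partial compactification $F_\lambda=F\cup D_\lambda$. If $\lambda\subset\cC$, then
$D_\lambda$ is a torus over the $0$-cusp (Type III). If $\lambda$ is isotropic,
$D_\lambda$ lies over a $1$-cusp (Type II).

\begin{definition}
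A {\it chart} is a smooth variety $S$ mapping to a simplicial toroidal
compactification of $F$, \'etale locally by a finite toric cover. Its boundary
$\Delta$ is snc. A {\it $\lambda$-chart} is a chart over $F_\lambda$, and we write
$D=\{t=0\}$ for its boundary. A {\it model} over $S$ is a normal variety $Y$,
projective over $S$ and equal to the pullback of $X$ over $S\setminus\Delta$, whose
other prime divisors are lc places over components of $\Delta$. It is
{\it reduced} if they all have multiplicity one.
\end{definition}

In the tube domain, $\vol$ is a constant multiple of $(({\rm Im}\,z)^2)^n$ for a
suitable $\Omega$. So $\Omega$ is tame on every chart. Moreover, along any curve
in a $\lambda$-chart which is transverse to $D$ at $y$,
\begin{equation}\label{hodge}
\vol=(a(y)+o(1))(-\log|t|)^k,\qquad
k=\begin{cases}2n&\text{in Type III,}\\ n&\text{in Type II,}\end{cases}
\end{equation}
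where $a$ is a {\it continuous} positive function on $D$. In particular there are
lc places over $D$, since otherwise $\vol$ would decay like a power of $|t|$.

A {\it Kummer cover} extracts roots of the local equations of $\Delta$. Any model
becomes reduced on such a cover, after normalizing, and reduced models are locally
stable by \eqref{logpoles}. Conversely, applying Theorem \ref{extend} on Kummer
covers and taking invariants gives a model for any choice of lc places.

Let $\Delta_Y$ be the reduced boundary of a model. Then $(Y,\Delta_Y)$ is lc and
$K_Y+\Delta_Y$ is trivial over $S$. Any of its lc places can be extracted on a
$\Q$-factorial dlt modification \cite{BCHM}, and by Proposition \ref{family} such a
modification does not change $X$. The lc places are the rational points of a finite
cone complex, independent of $Y$ up to subdivision, which maps to the fan. The
fiber over $\lambda$ is the {\it skeleton} $\Sk_\lambda$, compare \cite{NX16}. A
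section $s$ of a line bundle on a dlt modification gives a piecewise linear
function $v\mapsto v(s)$, concave on each cone.

Over a $\lambda$-chart, every lc center dominates $D$ by \eqref{logpoles}. So dlt
modifications are again models, and $\Sk_\lambda$ is the dual complex of a dlt
model over $F_\lambda$. It has pure dimension $k$.

\section{Recognizability}\label{sec:rec}

We first show that dlt models do not degenerate further along $D$. This is where
the continuity in \eqref{hodge} is used.

\begin{lemma}\label{strata}
Let $Y$ be a $\Q$-factorial dlt model over a $\lambda$-chart, and let $b\in D$. Let
$H=H_1\cap\dots\cap H_{r-1}$ be a general curve through $b$. Then $Y_H$ is normal.
Every lc center of $(Y_H,\Delta_Y|_{Y_H})$ is a component of $Z_b$ for a stratum $Z$
of $\Delta_Y$, and contains such a component with $Z$ minimal. At its generic
point, the pair $(Y,\Delta_Y+\sum f^*H_i)$ is snc.
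\end{lemma}

\begin{proof}
The last pair is lc by \eqref{logpoles}. In an lc pair, $j$ $\Q$-Cartier components
of the reduced boundary meet in codimension $j$ \cite[18.22]{Kol92}. At a generic
point of their intersection, the pair is the quotient of an snc pair by an abelian
group \cite[Prop.~34]{dFKX17}. Apply this at a generic point of $Z_b$, for any
stratum $Z$. We may assume that the group acts diagonally and without reflections.
It fixes the coordinates corresponding to the $f^*H_i$, since these divisors are
reduced and Cartier. So it fixes the preimage of $Z$ pointwise. But $Y$ is smooth
at the generic point of $Z$, so the group is trivial. Thus the pair is snc at the
generic points of $Z_b$. In particular $Y_H$ is regular in codimension one. It is
Cohen-Macaulay, hence normal.

By \eqref{mass} and \eqref{hodge}, a general point $y\in D$ satisfies
\begin{equation}\label{masses}
a(y)=\sum_{Z\ \rm minimal}\mu_Z\int_{Z_y}|\Res_Z\Omega|^2.
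\end{equation}
Restrict a minimal $Z$ to a general curve in $D$ through $b$. This is a family of
$K$-trivial varieties, lc by adjunction, and we apply \eqref{mass} to a dlt
modification of each connected piece. The volumes are bounded by \eqref{masses},
so the exponent is zero. Hence the only lc places are the components of $Z_b$, and
the integral over $Z_y$ converges to the integral over $Z_b$. As $a$ is continuous,
\eqref{masses} also holds for $y=b$.

Now apply \eqref{mass} to a dlt modification of $Y_H$ which is an isomorphism over
the snc locus. The exponent is $k$ by \eqref{hodge}, so the components of the $Z_b$
with $Z$ minimal are among its minimal strata. They already account for all of
$a(b)$, so there are no others. Thus every lc center of $Y_H$ contains one of these
components. The pair is snc at the generic point of that component, and the lemma
follows.
\end{proof}

Call an lc place $v$ over a $\lambda$-chart {\it split} if it has multiplicity one
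and its divisor $V$ has geometrically irreducible generic fiber over $D$. Near any
point of $D$, the lifts of $v$ to a suitable larger chart are split. Let $Y_v$ be
the model given by Theorem \ref{extend} when $v$ is the only chosen place.

\begin{lemma}\label{integral}
If $v$ is split, the fibers of $Y_v$ over $D$ are integral. If $Y$ is any reduced
model containing $V$, then $V_b$ is irreducible for all $b\in D$, and
$Y\dashrightarrow Y_v$ is an isomorphism at its generic point.
\end{lemma}

\begin{proof}
Let $V'$ be the strict transform of $V$ on a $\Q$-factorial dlt modification of
$Y_v$. The fiber $V'_b$ is connected. If two of its components met, their
intersection would contain an lc center as in Lemma \ref{strata}. But $V'_b$ is
smooth at the generic point of such a center. So $V'_b$ is irreducible, and so is
its image $(Y_v)_b$, which is reduced because it is slc.

Let $\cL$ be very ample on $Y$, and use it to define the sheaves $\cR_m$ of $Y_v$.
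Let $\zeta$ be a generic point of $V_b$. The morphism $Y\to S$ is smooth at $\zeta$,
so $V$ is the only boundary divisor through $\zeta$. Hence the sections in $\cR_m$
are regular sections of $\cL^m$ near $\zeta$. They include $f_*\cL^m$. So
$Y\dashrightarrow Y_v$ is defined and quasi-finite at $\zeta$, and is an open
immersion there by Zariski's main theorem. It sends $\zeta$ to the generic point of
$(Y_v)_b$, so $\zeta$ is unique.
\end{proof}

\begin{definition}\label{def:rec}
Let $R$ be an effective divisor on $X$, and let $v\in\Sk_\lambda$ be rational. We
call $R$ {\it $v$-primitive} if, for every $\lambda$-chart and every split lift of
$v$, the closure of $R$ in $Y_v$ contains no fiber over $D$. A nonzero $R$ is
{\it recognizable} if it contains no fiber of $X\to F$ and is $v$-primitive for all
$\lambda$ and $v$.
\end{definition}

A section $s$ of a power of $L$ is called $v$-primitive if its divisor is. This
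makes sense when $s$ is only given near $D_\lambda$ and is meromorphic along it.
Near the generic point of a fiber of $Y_v$, write $s=t^ju$ with $u$ regular and not
divisible by $t$. The condition says that $u$ is a unit. So it is unaffected by
enlarging the chart, and:
\begin{enumerate}
\item[(P1)] products of $v$-primitive sections are $v$-primitive, and so are the
monomials $q^g$;
\item[(P2)] primitivity depends only on the leading term, that is, it is unchanged
by adding a section $s'$ with $v(s')>v(s)$;
\item[(P3)] by Lemma \ref{integral}, it can be tested on any reduced model
containing $V$, where it says that the closure of $R$ contains no $V_b$.
\end{enumerate}

\begin{proposition}\label{criterion}
For a relatively ample effective divisor $R$ on $X$ and a ray $\lambda$, the
following are equivalent:
\begin{enumerate}
\item $R$ is $v$-primitive for a dense set of $v\in\Sk_\lambda$.
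\item Each point of $D_\lambda$ is the image of a point $b$ of a $\lambda$-chart,
with a reduced model on which the closure of $R$ is $\Q$-Cartier, relatively ample,
and contains no lc center of the fiber over $b$.
\item $R$ is $v$-primitive for all rational $v\in\Sk_\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume (1), and write a multiple of $R$ locally over the base as ${\rm div}(s)$.
Subdivide the dual complex of a dlt model so that $v(s)$ is affine on each cell.
On a large enough chart, apply Theorem \ref{extend} to the vertices, with
$a_v=v(s)$. On the resulting model $Y$, the closure $\overline R$ is the divisor of
$s$, so it is $\Q$-Cartier and ample. By concavity, each section $s'\in\cR_m$
satisfies $v(s')\geq m\,v(s)$ on the whole skeleton. For $m$ divisible these
sections generate $\cO(m\cL)$, so $\overline R$ contains no lc center of
$(Y,\Delta_Y)$.

Suppose $\overline R$ contains an lc center of $Y_b$. Let $Y'\to Y$ be a
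$\Q$-factorial dlt modification. The pullback of $\overline R$ has no boundary
components. By adjunction and Lemma \ref{strata}, it contains a component $Z'$ of
$Z_b$ for a minimal stratum $Z$. Choose $v$ in the interior of the simplex of $Z$
such that $R$ is $v$-primitive, and extract its divisor $V$. Since $V\to Z$ is
surjective, some component of $V_b$ maps to $Z'$. It lies in the closure of $R$.
After enlarging the chart, this contradicts (P3). So (2) holds.

Assume (2). Extract a given $v$ over the model $Y$, and enlarge the chart so that
the result is reduced. The components of $V_b$ map onto lc centers of $Y_b$, so they
do not lie in the closure of $R$. Thus (3) holds by (P3).
\end{proof}

In case (2), $(Y,\epsilon\overline R)$ is a family of stable pairs near $b$. The
irreducible components of the moduli space of such pairs, for
$0<\epsilon\ll1$, are projective \cite{KX20}. Let $\oF^R$ be the normalization in
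$\C(F)$ of the closure of the pairs $(X_b,\epsilon R_b)$. Dividing by $\Aut_0$ has
done no harm:

\begin{lemma}\label{quotient}
One gets the same space $\oF^R$ from the hyperk\"ahler manifolds and the preimages
of $R$. If $R$ is $G$-invariant, it is a canonical choice of polarizing divisor for
$F_0$, and $\oF_0^R=\oF^R/G$.
\end{lemma}

\begin{proof}
Take a smooth projective variety, generically finite over $F$, which carries a
stable family of hyperk\"ahler pairs with a fiberwise action of $\Aut_0$. The action
preserves the volume form, so the quotient map is \'etale in codimension one. Hence
the quotient is the stable family extending $(X,\epsilon R)$. The classes
$f_*(K+\epsilon R)^{d+1}$ of the two families are proportional, and each is pulled
back from an ample class on the moduli space \cite{PX17}. So the two classifying
maps contract the same curves, which proves the first statement. The second
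follows, since a hyperk\"ahler pair determines its polarization.
\end{proof}

Theorem \ref{second} now follows from (P1) and the next result.

\begin{theorem}\label{semitoroidal}
If $R$ is recognizable, $\oF^R$ is a semitoroidal compactification of $F$.
\end{theorem}

\begin{proof}
By \cite[Thm.~5.14]{AE23}, a normal compactification of a Type IV quotient is
semitoroidal if it is dominated by a toroidal compactification and dominates $F^*$.

The rational map $\pi\colon F\dashrightarrow\oF^R$ is regular on $F$ and, by
Proposition \ref{criterion}, on the charts covering each $F_\lambda$. By Zariski's
main theorem it is regular on $F_\lambda$. Let $\mathfrak a$ be the base ideal of
$\pi$ on a smooth projective toroidal compactification. The order of $\mathfrak a$
along $D_\lambda$ is a piecewise linear function of $\lambda$. Pass to a smooth
projective refinement $B'$ on whose cones it is linear. Then the base ideal
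$\mathfrak a'$ of $\pi$ on $B'$ has order zero along every $D_\lambda$, so it pulls
back to the base ideal on $F_\lambda$, which is trivial. Now let $w$ be the order of
vanishing at a boundary point of $B'$. Its values on the boundary equations define
a ray $\lambda$, and $w$ has a center on $F_\lambda$. So $w(\mathfrak a')=0$, and
$\pi$ is regular on $B'$.

Let $B''\to B'$ be a normal Galois cover carrying the stable family. Over the
generic point of each boundary divisor this family is a reduced model. So its
relative canonical bundle is the pullback of $\cH^n$. On a curve contracted by
$\pi$ the family is isotrivial, so $\cH$ has degree zero and the curve is
contracted in $F^*$. Hence $\oF^R\to F^*$ is a morphism.
\end{proof}

The next lemma lets us locate walls of the semifan. For a rational function $h$ on
$X$, put $m_h(\lambda)=\min_{v\in\Sk_\lambda}v(h)$.

\begin{lemma}\label{wall}
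Let $R$ be recognizable. Let $h$ have polar divisor at most $R$ on $X$, with
$m_h(\lambda)\geq0$ for all $\lambda$. On the rational points in the interior of a
maximal cone of the semifan, $m_h$ is either identically zero or nowhere zero.
\end{lemma}

\begin{proof}
The cone corresponds to a point $o\in\oF^R$, and $\pi(D_\lambda)=o$ for all
$\lambda$ in its interior. Choose $B'$ and $B''$ as above, with $B'$ containing two
given such divisors. The boundary divisors of the stable family over $B''$ are lc
places. So $h$ is a regular section of $\cO(R)$ on that family, and a power of $h$
is a section of a line bundle.

Over a complete curve mapping to $o$, the family of pairs becomes trivial after a
finite cover, so this section is constant. Also $\pi^{-1}(o)$ is connected, and $h$
is Galois invariant. Hence $h$ vanishes identically on all fibers over
$\pi^{-1}(o)$ or on none. If it vanishes over $D_\lambda$, then $h^j/t$ is a section
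of $\cO(jR)$ for some $j>0$. As $R$ contains no lc center, this gives
$m_h(\lambda)>0$. The converse is clear, since the components over $D_\lambda$ are
lc places.
\end{proof}

\section{Sections near a cusp}\label{sec:local}

Let $\sigma$ be a maximal simplicial cone of an admissible fan, with interior
$\sigma^\circ$. The toroidal compactification is an algebraic space, so there is a
chart $(S,0)$ at the fixed point of $\sigma$. Let $t_1,\dots,t_r$ be equations of its
boundary and $(\cO,\fm)$ its local ring. Let $Y$ be a reduced model with a very ample
line bundle $\cL$, and let $M=(f_*\cL)_0$. Orders of sections are measured with
respect to $\cL$. A basis $e_i$ of $M$ is {\it $v$-orthogonal} if
$$v\big(\textstyle\sum c_ie_i\big)=\min_i\,(v(c_i)+v(e_i))\quad\text{for all }c_i\in\cO.$$

\begin{lemma}\label{orth}
Given lc places $v_1,\dots,v_l$ over $\sigma^\circ$, some basis of $M$ is orthogonal
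for all of them.
\end{lemma}

\begin{proof}
Scale each $v_j$ to take integer values. Consider the smooth variety $S^+$ with
coordinates $u_1,\dots,u_r,z_1,\dots,z_l$ defined over $S$ by
$$t_i=u_i\prod_j z_j^{v_j(t_i)}.$$
The torus $\mathbb G_m^l$ acts on $S^+$ over $S$, and the open set $\prod z_j\neq0$ is
$S\times\mathbb G_m^l$. The pullback of $\Omega$ is tame. We apply
Theorem \ref{extend} to $S^+$. Over $u_i=0$ we choose the components of the pullback
of $Y$. Over $z_j=0$ we choose the Gauss extension of $v_j$ in which $z_j$ has value
$1$ and the other $z$'s have value $0$. It has multiplicity one. It is an lc place
because $\dlog u\wedge\dlog z=\dlog t\wedge\dlog z$. We take the integers $a_v$ from
$\cL$. After localizing $S$ at $0$, we get
$$\cR_1=\bigoplus_{\alpha\in\Z^l}\{s\in M\mid v_j(s)\geq\alpha_j\text{ for all }j\}\,z^{-\alpha}.$$
This is a projective graded module over the coordinate ring of $S^+$, which is given
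by the same formula with $\cO$ in place of $M$. That ring has a unique maximal
homogeneous ideal. So $\cR_1$ has a homogeneous basis $e_iz^{-\alpha^{(i)}}$. Comparing
graded pieces in which all entries of $\alpha$ but the $j$th are very negative shows
that the $e_i$ are a $v_j$-orthogonal basis.
\end{proof}

For a rational ray $\lambda$ in $\sigma^\circ$, the weighted blow-up of $0\in S$
contains a $\lambda$-chart whose boundary $D$ is the open exceptional torus. We call
$v\in\Sk_\lambda$ split if it is so on this chart.

\begin{lemma}\label{basis-primitive}
The lifts of a rational $v\in\Sk_\lambda$ to a sufficiently divisible Kummer cover of
$S$ are split. If $v$ is split, any member of a $v$-orthogonal basis is $v$-primitive.
\end{lemma}

\begin{proof}
First make the multiplicity one. The morphism $V\to D$ is then smooth at the generic
points of all its fibers. So the algebraic closure of $\C(D)$ in $\C(V)$ defines an
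\'etale cover of the torus $D$, and a further Kummer cover splits it.

By orthogonality, the sheaf $\cR_1$ of $Y_v$ has basis $t^{-v(e_i)}e_i$, where
$v(t)=1$. By Theorem \ref{extend}(3), each of these sections is nonzero at a generic
point of every fiber over $D$. The fibers are integral by Lemma \ref{integral}.
\end{proof}

Let $\widehat\cO$ and $\widehat M$ be the completions. A place over $\sigma^\circ$ has
$v(\fm)>0$, so orthogonality passes to the completion. By (P2), primitivity makes
sense for formal sections. Let $\Xi$ be the finite set of closed points of $Y_0$ which
are centers of lc places over $\sigma^\circ$. Fix $s_0\in\widehat M$ with $v(s_0)=0$ for
all lc places $v$.

\begin{lemma}\label{trace}
For $x\in\Xi$ there is an $\widehat\cO$-linear map $\ell\colon\widehat M\to\widehat\cO$
with $\ell(s_0)=1$ and the following property. On every Kummer cover,
$v(\ell(s))\geq v(s)$ for all sections $s$ and all lc places $v$ centered at $x$.
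\end{lemma}

\begin{proof}
Each place on each cover cuts out a closed affine subspace of
${\rm Hom}(\widehat M,\widehat\cO)$. This module is linearly compact, so it suffices to
satisfy finitely many of the conditions. We may assume they concern a Galois
invariant set of places on a single cover. Take a basis $e_i$ on that cover as in
Lemma \ref{orth}, and write $s_0=\sum c_ie_i$. Since $s_0(x)\neq0$, there is an $i$ with
$c_i(0)\neq0$ and $e_i(x)\neq0$. Then $v(e_i)=0$ for all places centered at $x$, so
$c_i^{-1}e_i^*$ has the required property. Its average over the Galois group is
defined over $\widehat\cO$.
\end{proof}

Now fix a smooth projective toroidal compactification $\widetilde B$, no cone of which
has two isotropic rays. Fix a $\Q$-factorial dlt modification $\widetilde Y$ of a model
over $\widetilde B$, with a very ample line bundle $\widetilde\cL$, and let $L$ be its
restriction to $X$. Let $E\subset\widetilde B$ be the reduced preimage of the $0$-cusps,
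and put $\delta(v)=v(E)$. This is a piecewise linear function of $\lambda$, positive on
$\cC$ and zero on the isotropic rays.

\begin{definition}
A cone $\sigma$ as above is {\it small} if it has at most one isotropic ray. We write
$\sigma^\flat$ for the union of $\sigma^\circ$ with this ray and the origin.
\end{definition}

\begin{proposition}\label{local}
Let $\sigma$ be small, and let $\sigma'\subset\sigma^\flat$ be a finite union of rational
polyhedral cones. Near the fixed point of $\sigma$ there are analytic sections $p,p'$
of a power of $L$, meromorphic along the boundary, such that:
\begin{enumerate}
\item Measured by $\widetilde\cL$, the orders $|v(p)|$ and $|v(p')|$ are at most a
constant times $\delta(v)$, for all lc places $v$ over $\sigma'$.
\item $p$ and $p'$ are $v$-primitive for all rational $v$ over $\sigma'\cap\cC$.
\item For rational $\lambda\in\sigma'\cap\cC$, the function $v(p'/p)$ on $\Sk_\lambda$ has
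minimum $0$, and is not constant on any non-empty open set.
\end{enumerate}
\end{proposition}

\begin{proof}
The germ $(S,0)$ is a Galois cover of the germ at the fixed point, with group $\mu$.
Using Theorem \ref{extend} with $\mu$-invariant data, choose $(Y,\cL)$ equivariantly. If
$\sigma$ has an isotropic ray $e$, we require that over the generic point of $D_e$ it be
the normalized pullback of $\widetilde Y$ and of a power of $\widetilde\cL$. The orders
measured by the two models then differ by a piecewise linear function vanishing over
$e$. This is $O(\delta)$ on $\sigma'$, so we may measure by $\cL$. Replacing $\cL$ by a
power and $s_0$ by the norm of a general section, we may assume that $s_0$ is convergent
and $\mu$-invariant.

Let $x\in\Xi$, take $\ell$ as in Lemma \ref{trace}, and put $W_x=\ker\ell$. For $v$
centered at $x$, on any Kummer cover, we have
\begin{equation}\label{splitting}
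v(cs_0+s)=\min(v(c),v(s))\qquad\text{for $c$ a function on the base and }s\in W_x.
\end{equation}
Let $s_x$ be a general linear combination of a basis of $W_x$. All lc places are monomial
at finitely many points of a log resolution. So for all of them at once,
$v(s_x)=\min_{s\in W_x}v(s)$.

Modulo $\fm$, the map $\ell$ kills the sections vanishing at $x$. Hence the base locus of
$W_x$ meets $Y_0$ only in $x$, and it is finite over $\widehat\cO$. So $v(s_x)=0$ for $v$
over $\sigma^\circ$ not centered at $x$. Also $v(s_x)=0$ for $v$ over $e$, because the
strata of $\widetilde Y$ over $D_e$ have relative dimension at least $d-n>0$. By piecewise
linearity, $v(s_x)=O(\delta)$ on $\sigma'$.

We check that $s_0$ and $s_x$ are $v$-primitive for rational $v$ over $\sigma^\circ$. Pass
to a cover on which $v$ is split, and take a $v$-orthogonal basis. A section of the
smallest possible order can be exchanged for a member of this basis, since $v(\fm)>0$.
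This deals with $s_0$, and with $s_x$ if $v$ is not centered at $x$. If $v$ is centered at
$x$, take $e_1=s_0$ and replace each other $e_i$ by $e_i-\ell(e_i)s_0$. The basis is still
orthogonal, and it now contains a basis of $W_x$. As $s_x$ has the smallest order in $W_x$,
it can be exchanged for one of these. In all cases Lemma \ref{basis-primitive} applies.

Let $v$ lie in the interior of a maximal simplex of $\Sk_\lambda$. On the pullback of $Y$
to the $\lambda$-chart, the boundary is $Y_0\times D$. The center of $v$ there is an lc
center which is finite over $D$, as $k=d$. By adjunction it has the form $\{x\}\times D$,
and so $x\in\Xi$. We claim that $v(s_x)$ is not constant near $v$. Suppose it is. Moving $v$
slightly, we may assume that it is rational and that, in snc coordinates on a dlt model, a
single monomial of $s_x/s_0$ has least order. Constancy means that its exponent is
proportional to that of $t$. So the leading term of $s_x/s_0$ is algebraic over the leading
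terms of functions on the base. On a cover where $v$ is split, it is therefore the leading
term of such a function $c$. Then $v(s_x-cs_0)>v(s_x)$, contradicting \eqref{splitting}.

The function $v(s_x)$ does not depend on the choice of $\ell$ for $v$ centered at $x$. Indeed,
by \eqref{splitting}, projection along $s_0$ between two choices of $W_x$ preserves $v$. In
particular, if $\gamma\in\mu$ and $\gamma x'=x$, then $v(\gamma s_{x'})=v(s_x)$ for these $v$.

On $\sigma'$, the order $v(\fm)$ is at least a positive multiple of $\delta(v)$. So we can
replace each $s_x$ by a convergent section, congruent to it modulo a high power of $\fm$,
without changing its leading terms over $\sigma'\cap\cC$. Now put
$$p=s_0^{\,|\mu||\Xi|},\qquad p'=\prod_{x\in\Xi}\ \prod_{\gamma\in\mu}\gamma s_x.$$
These sections are $\mu$-invariant, so they descend, and (1) and (2) hold. For $v$ centered at
$x$ we have $v(p'/p)=|\mu|\,v(s_x)$, so this function is nowhere locally constant. It is
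non-negative, and it vanishes on the components of $Y_0\times D$. This proves (3).
\end{proof}

\section{Construction of the divisor}\label{sec:glue}

At each $0$-cusp, finitely many rational vectors $\xi_j\in\cC$ define a function
$$\psi(\lambda)=\min_{\gamma,j}\ \gamma\xi_j\cdot\lambda,$$
where $\gamma$ ranges over the stabilizer of the cusp in $\Gamma$. Its domains of linearity
form an admissible fan \cite{Loo14}. Let $\sigma_j$ be the cone on which $\psi=\xi_j$, and let
$\St(\sigma_j)$ be the union of the cones meeting $\sigma_j\cap\cC$. The {\it link} of an
isotropic ray $e$ is the projectivization of the image of $\cC$ modulo $e$. We identify it with
any horosphere at $e$ in the hyperbolic space $\mathbb P\cC$.

\begin{lemma}\label{fan}
Let $o$ be a point of $\mathbb P\cC$, or a point in the link of an isotropic ray $e$. We can
choose the $\xi_j$, at all cusps, so that:
\begin{enumerate}
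\item $\psi$ defines a projective toroidal compactification $B$.
\item Each $\St(\sigma_j)$ lies in $\sigma^\flat$ for some small cone $\sigma$.
\item In the first case, $o$ is interior to $\sigma_1$ and $\St(\sigma_1)$ has no isotropic ray.
In the second case, $\sigma_1$ contains $e$ and $o$ is interior to its link.
\end{enumerate}
\end{lemma}

\begin{proof}
We first produce small cones. Let $\xi\in\cC$ be rational. Let $\sigma$ be a rational simplicial
cone whose rays lie in the interior of the Dirichlet domain of $\xi$, except possibly for one
isotropic ray $e'$ with $\xi\cdot\gamma e'>\xi\cdot e'$ whenever $\gamma e'\neq e'$. Suppose
$\sigma$ is defined by rational inequalities $g_i\geq0$. For small rational $\epsilon>0$, it is a
cone of the fan defined by the vectors $\xi$ and $\xi+\epsilon g_i$, as one checks on its rays.
So $\sigma$ is small.

Every point of $\mathbb P\cC$ is interior to such a cone. Taking $\xi$ deep in a horoball at $e'$,
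every point of the link of $e'$ is interior to the link of such a cone. Modulo $\Gamma$, the links
and the complement of any system of horoballs are compact. So finitely many orbits of the sets
$\sigma^\flat$ cover $\cC^+$, with a Lebesgue number in the following sense. Remove the horoballs
$\{\xi^2=1,\ \xi\cdot e'<\eta\}$, for $e'$ primitive and $\eta$ small. Then every sufficiently small
ball in what remains lies in a single $\sigma^\flat$. If the ball is near the horosphere at $e'$, the
same holds for its convex hull with $e'$.

Take for the $\gamma\xi_j$ rational approximations to a fine invariant net in the complement of the
horoballs, containing a fine net on each horosphere. We arrange that $\xi_j\cdot e'=\eta$ for the
latter points, and $\xi_j\cdot e'>\eta$ otherwise. Each $\sigma_j$ is then either of small diameter or
a thin tube ending at an isotropic ray, which gives (2). We have $\psi(e')=\eta$ for all primitive
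$e'$, so the functions at different cusps agree on the Type II divisors. Thus (1) holds by
\cite[Ch.~IV, Sec.~2]{AMRT}. For (3), take $\eta$ small and put a point of the net very close to $o$.
\end{proof}

We scale $\psi$ so that the $\xi_j$ are integral and $A=\cH^a(-\sum\psi(\lambda)D_\lambda)$ is an ample
line bundle on $B$, for some $a$. A {\it neighborhood} of a point $o$ in a link will mean a polyhedral
cone containing $e$ whose link is a neighborhood of $o$.

\begin{proposition}\label{glue}
Let $o$ be as in Lemma \ref{fan}, and let $g$ be an integral linear form on $\cC$, with $g\cdot e=0$ in
the second case. There are a recognizable divisor $R$, a function $h$ satisfying the hypotheses of
Lemma \ref{wall}, and a neighborhood $\cN$ of $o$ on whose rational points
$m_h(\lambda)=\max(0,g\cdot\lambda)$.
\end{proposition}

\begin{proof}
Take $B$ from Lemma \ref{fan}, discarding any $\xi_j$ whose cone is not maximal. Let $\widetilde B\to B$ be
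a smooth projective refinement, and choose $\widetilde Y$, $\widetilde\cL$ and $E$ as in
Section \ref{sec:local}. Let $\rho\colon\widetilde Y\to B$ be the projection, and let $B_\infty\subset B$ be
the reduced preimage of the $0$-cusps. Proposition \ref{local}, applied with $\sigma'=\St(\sigma_j)$, gives
sections $p_j,p_j'$. After taking powers they all have the same degree, which we may assume is one.

{\it Step 1: Separating the leading terms.} For integers $\nu>r$ and $0\leq a_j<\nu$, put
$$s_j=p_j^{\,\nu-a_j}(p_j')^{a_j}\quad(j\geq1),\qquad s_0=q^g\,(p_1'/p_1)\,s_1.$$
We also put $\xi_0=\xi_1$ and $\sigma_0=\sigma_1$. We claim that for general $(\nu,a_j)$, and all $i\neq j$,
the function $v(s_i/s_j)$ is nowhere locally constant on $\Sk_\lambda$ whenever $\lambda\in\cC$ lies in both
stars, up to $\Gamma$.

For $\{i,j\}=\{0,1\}$ this is Proposition \ref{local}(3). In the other cases we may assume $j\geq2$. Subdivide
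the finite cone complex of $\widetilde Y$ so that all $v(p_i)$ and $v(p_i')$ are linear on each cone where
they are defined. Consider a cone whose fibers over $\cC$ have dimension $d$. The slope of $v(s_j/s_i)$ along
these fibers is an affine function of $\nu$ and the exponents. The coefficient of $a_j$ in it is the slope of
$v(p_j'/p_j)$, which is nonzero. So we need only avoid finitely many proper affine subspaces. This proves the
claim.

By Proposition \ref{local}(1) and the hypothesis on $g$, there is an integer $c>0$ with
\begin{equation}\label{bound}
|v(s_j)|\leq c\,\delta(v)\qquad\text{for all $j$ and all lc places $v$ over }\St(\sigma_j).
\end{equation}

{\it Step 2: Gluing.} Let $\cE_i=\rho_*\widetilde\cL^\nu(-iE)$ and $\mathcal Q=\cE_{-c}/\cE_{c+1}$. The sheaf
$\mathcal Q$ is supported on $B_\infty$. The cones in $\St(\sigma_j)$ which meet $\cC$ define an open set
$U_j\subset B_\infty$. These cones are pairwise inequivalent under $\Gamma$, because their interiors lie in
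the interior of a small cone. A neighborhood of $U_j$ maps to the toroidal compactification containing that
cone, and $U_j$ maps to the fixed point. So by \eqref{bound}, $s_j$ is an analytic section of $\cE_{-c}$ near
$U_j$.

The monomial $q^{\xi_j}$ is a section of $A$ near $U_j$. On $B_\infty$ it is nonzero exactly on the strata
given by faces of $\sigma_j$. The closure $Z_j$ of these strata in $B_\infty$ is contained in $U_j$. Outside
$Z_j$, a fixed power of $q^{\xi_j}$ annihilates $\mathcal Q$. So for $N\gg0$ the term
$$T_j=q^{N\xi_j}s_j$$
extends by zero to a global section of $\mathcal Q\otimes A^N$, which is algebraic by GAGA. By Serre's
theorems, for $N\gg0$ the sum $\sum_{j\geq0}T_j$ lifts to a section $s\in H^0(B,\cE_{-c}\otimes A^N)$, and
$\cE_{c+1}\otimes A^N$ is globally generated. We take a general lift $s$, and let $R$ be its divisor on $X$.

{\it Step 3: The interior and Type II.} For $b\in B\setminus B_\infty$, consider the components of
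$\widetilde Y_b$ and of its intersections with the strata of $\widetilde Y$. They have positive dimension, and
they form a constructible family of dimension at most $r$. The lifts of $\sum T_j$ form an affine space. As
$\widetilde\cL$ is very ample and $\nu>r$, vanishing on one of these subvarieties imposes more than $r$
conditions on the lift. So a general $s$ vanishes on none of them.

In particular $R$ contains no fiber over $F$. By Lemma \ref{strata}, over a Type II divisor the zero locus of
$s$ contains no lc center of a fiber, and this remains true on a Kummer cover. By
Proposition \ref{criterion}, $R$ is $v$-primitive for all $v$ over isotropic rays. Also $v(s)=0$ for these $v$.

{\it Step 4: Type III.} Let $\lambda\in\cC$ be rational and $v\in\Sk_\lambda$. We measure orders by
$\widetilde\cL^\nu\otimes A^N$. Near the image of $D_\lambda$ in $B$, the section $s$ is the sum of those $T_j$
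for which this image lies in $Z_j$, and of an error of order at least $(c+1)\delta(v)$. For these $j$, after
translating by $\Gamma$, we have $\lambda\in\St(\sigma_j)$ and
$$v(T_j)=N\big(\xi_j\cdot\lambda-\psi(\lambda)\big)+v(s_j).$$
One of the cones $\sigma_j$ contains $\lambda$, and for it $v(T_j)\leq c\,\delta(v)$ by \eqref{bound}. So the
least of the $v(T_j)$ is smaller than the order of the error. By Step 1, for $v$ in a dense open subset of
$\Sk_\lambda$ the numbers $v(T_j)$ are distinct. For such $v$, the section $s$ has the same leading term as a
single $T_j$. If $v$ is also rational, $s$ is $v$-primitive by (P1), (P2) and Proposition \ref{local}(2). By
Proposition \ref{criterion}, we conclude that $R$ is recognizable. By continuity, $v(s)=\min_jv(T_j)$ for all
$v\in\Sk_\lambda$.

{\it Step 5: The function $h$.} Lift $T_0$ to $s'\in H^0(B,\cE_{-c}\otimes A^N)$, and put $h=s'/s$. Its poles on
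$X$ are bounded by $R$. Steps 3 and 4 give $v(s')\geq v(s)$ for all lc places $v$, so $h$ satisfies the
hypotheses of Lemma \ref{wall}.

Let $\cN$ be a polyhedral neighborhood of $o$ contained in $\sigma_1^\circ$, apart from the origin and the ray
$e$. On $\cN$, each of the finitely many other relevant functions $\gamma\xi_j\cdot\lambda-\psi(\lambda)$ is at
least a positive multiple of $\delta$. So if $N$ is large, all other terms have greater order than $T_0$ and
$T_1$ over $\cN\cap\cC$. There we get
$$v(h)=v(T_0)-\min(v(T_0),v(T_1))=\max\big(0,\ g\cdot\lambda+v(p_1'/p_1)\big).$$
By Proposition \ref{local}(3), the minimum over $\Sk_\lambda$ is $\max(0,g\cdot\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Modulo $\Gamma$, the fan $\Sigma$ has finitely many cones of codimension one meeting $\cC$. Let $g$ be an
equation for one of these walls. Apply Proposition \ref{glue} to $g$ and to each point $o$ of the wall,
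including the points of its links at its isotropic rays. By compactness, the interiors of finitely many of the
resulting neighborhoods $\cN$ cover the part of the wall in $\cC$. Do this for all walls, and let $R$ be the sum
of the resulting divisors and their $G$-translates. We add one more such orbit if necessary, so that $R\neq0$.
(If there are no cusps, Step 3 alone provides it.) Then $R$ is $G$-invariant and recognizable. By
Theorem \ref{semitoroidal}, $\oF^R$ is semitoroidal.

All the functions $h$ have poles bounded by $R$, so Lemma \ref{wall} applies to them. Let $\tau$ be a maximal
cone of the semifan. If $\tau^\circ$ met a wall of $\Sigma$, then inside some $\cN$ it would contain rational
points with $g>0$ and rational points with $g<0$. The function $m_h$ is positive at the former and zero at the
latter, a contradiction. So $\tau$ lies in a cone of $\Sigma$.

The cones of a semifan are locally rational polyhedral, so it follows that they are all rational polyhedral.
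The data of a semifan at the $1$-cusps are determined by its cones near the isotropic rays, and are therefore
trivial. So the semifan is a fan refining $\Sigma$. It is $\Gamma_0$-invariant because $R$ is $G$-invariant. By
Lemma \ref{quotient}, $\oF_0^R=\oF^R/G$ is the corresponding toroidal compactification of $F_0$.
\end{proof}

\begin{remark}
The symplectic form enters only through Proposition \ref{family} and the formula for $\vol$. No algebraic
cycles on the fibers are needed, which is why the proof does not depend on the deformation type.
\end{remark}

\begin{question}
Are the ample uniruled divisors on a generic polarized hyperk\"ahler manifold recognizable in the sense of
Definition \ref{def:rec}? By Theorem \ref{second}, they would give distinguished semitoroidal
compactifications.
\end{question}

\end{document}
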